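\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\tl}{t_{\diamond}}
\newcommand{\Pl}{P_{\diamond}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Cover times and cutoff for lamplighter chains on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
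We prove that the lamplighter chain over a sequence of finite weighted graphs has a total variation cutoff if and only if the maximal hitting time is negligible compared with the cover time.
The window is at most of order $\sqrt{\thit\tcov}$, and this bound is attained.
Over sparse graphs, the product condition also characterises cutoff when the lamps follow any fixed lazy reversible chain.
For the uniform random recursive tree, cutoff occurs at time $2en(\log n)^2$.
\end{abstract}

\maketitle

A \textbf{lamplighter chain} is built from two irreducible aperiodic Markov chains, each on a finite set with at least two elements.
These are the \textbf{base chain} $P$ on $V$, with stationary law $\pi$, and the \textbf{lamp chain} $Q$ on $H$, with stationary law $\nu$.
The state $\Xi_t=(\sigma_t,X_t)\in H^V\times V$ records a lamp at every site and the position of a walker.
In one step, the lamp at the walker's position makes a $Q$-transition, the walker makes a $P$-transition, and the lamp at its new position makes a $Q$-transition.
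We write $\Pl$ for the resulting transition matrix and $\Pi=\nu^{\otimes V}\times\pi$ for its stationary law.
The lamps are \textbf{standard} if $Q(h,\cdot)$ is uniform on $H$ for every $h$.
The classical lamplighter walk on a graph has standard lamps with $H=\{0,1\}$, and $P$ is the lazy simple random walk.
Here \textbf{lazy} means that $P(x,x)\ge 1/2$ for all $x$.

For the base chain, let $\tau_v:=\inf\{t\ge0:X_t=v\}$ and $\taucov:=\max_v\tau_v$, and put
\[
 \thit:=\max_{x,v}\E_x[\tau_v],\qquad \tcov:=\max_x\E_x[\taucov].
\]
Let $d_P(t):=\max_x\|P^t(x,\cdot)-\pi\|_{\mathrm{TV}}$ and $\tmix:=\min\{t:d_P(t)\le1/4\}$.
For the lamplighter chain, put
\[
 d_\xi(t):=\|\Pl^t(\xi,\cdot)-\Pi\|_{\mathrm{TV}},\qquad d(t):=\max_\xi d_\xi(t),\qquad \tl(\eps):=\min\{t:d(t)\le\eps\},
\]
and $\tl:=\tl(1/4)$.
A sequence of lamplighter chains has \textbf{cutoff} if $\tl(\eps)/\tl(1-\eps)\to1$ for every $\eps\in(0,1)$.
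We usually suppress the index of the sequence.

The link between lamplighter chains and cover times goes back to H\"aggstr\"om and Jonasson~\cite{HJ}, who treated the complete graph and the cycle.
Peres and Revelle~\cite{PR} showed that the classical chain has relaxation time of order $\thit$ and mixing time of order $\tcov$; see also \cite[Chapter~19]{LP}.
When $\thit=o(\tcov)$, they placed the mixing time between $(\frac12-o(1))\tcov$ and $(1+o(1))\tcov$, and for the two-dimensional torus they proved cutoff at $\tcov$.
Miller and Peres~\cite{MP} proved cutoff at $\tcov/2$ for a class of uniformly locally transient graphs, which includes the tori of dimension at least three.
Dembo, Ding, Miller and Peres~\cite{DDMP} obtained the intermediate ratios on thin three-dimensional tori.
Dembo, Kumagai and Nakamura~\cite{DKN} showed that fractal graphs give cutoff when the spectral dimension is greater than two, and none when it is less than two.
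Each of these cutoff results rests on a detailed study of the unvisited set in the geometry at hand.
As far as we know, the factor of two left by Peres and Revelle has not been removed in general.

The question is a case of a proposal of Peres, that natural reversible chains should have cutoff whenever they satisfy the \textbf{product condition}, meaning that the relaxation time is negligible compared with the mixing time.
This fails for general chains \cite[Chapter~18]{LP}, but it holds for birth-and-death chains~\cite{DLP} and for walks on trees~\cite{BHP}, and a strengthened condition suffices under nonnegative curvature~\cite{Salez}.
Our main result is that it holds for lamplighter chains, with no assumption on the geometry of the base.

\begin{thm}\label{thm:main}
Consider a sequence of lamplighter chains with standard lamps and lazy reversible base chains.
The sequence has cutoff if and only if $\thit=o(\tcov)$.
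\end{thm}

By a theorem of Aldous~\cite{Aldous91}, this is also the condition for the cover time to be concentrated.
Theorem~\ref{thm:main} comes from the following estimate, whose first part does not require reversibility.

\begin{thm}\label{thm:profile}
There are universal constants $C,c>0$ such that, for every lamplighter chain with standard lamps and every $t\ge0$,
\begin{equation}\label{eq:profile}
 \bigl|d(t)-\ind_{\{t<\tl\}}\bigr|\le C\exp\left(-\frac{c\,(\sqrt t-\sqrt{\tl})^2}{\theta}\right),\qquad\text{where }\theta:=\thit+\tmix.
\end{equation}
If $P$ is lazy and reversible, then $\theta\le4\thit$ and
\begin{equation}\label{eq:location}
 \sqrt{\tcov/2}-C\sqrt{\thit}\le\sqrt{\tl}\le\sqrt{\tcov}+C\sqrt{\thit}.
\end{equation}
\end{thm}

In the lazy reversible case we thus have $\tl(\eps)-\tl(1-\eps)=O_\eps(\sqrt{\thit\tcov})$.
Appendix~\ref{app:window} shows that this order cannot be improved.
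The bounds \eqref{eq:location} are a quantitative form of those in \cite{PR}.
We do not obtain a general formula for the position of $\tl$ between them.

For general lamp chains, the order of the mixing time over regular graphs was studied by Komj\'athy and Peres~\cite{KP}.
We prove cutoff in this setting by a second method.
Let $r$ be the least integer such that $Q^r(h,h')\ge\nu(h')/2$ for all $h,h'$, let $\pi_{\min}:=\min_x\pi(x)$, and set
\[
 \Theta:=\theta+\frac{r}{\pi_{\min}}+\max_{x,y:\,P(x,y)>0}\frac1{\pi(x)P(x,y)}.
\]

\begin{thm}\label{thm:general}
Every sequence of lamplighter chains with $\Theta=o(\tl)$ has cutoff.
\end{thm}

Here both $P$ and $Q$ may vary along the sequence, and neither needs to be reversible.
The last term in $\Theta$ restricts the theorem to base graphs that are not too dense.

\begin{cor}\label{cor:sparse}
Fix a reversible lamp chain with nonnegative eigenvalues, for example a lazy one.
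Let $P$ be the lazy simple random walk on a connected graph with $n\to\infty$ vertices and $O(n)$ edges.
Then the lamplighter chain has cutoff if and only if it satisfies the product condition.
In particular, it has cutoff whenever $\thit=o(\tcov)$.
\end{cor}

Angel, Goldschmidt and Michaeli~\cite{AGM} recently found the cover times of random recursive trees and linear preferential attachment trees, and for these we can locate the cutoff.
Fix $a\ge0$, or $a=-1/k$ for an integer $k\ge2$.
Grow trees $T_1\subset T_2\subset\cdots$ from a single root by attaching each new vertex to an existing one, chosen with probability proportional to $1+a\cdot(\text{number of children})$.
Let $w>-1$ solve $we^w=a/(2\sqrt e)$, and put $\kappa^2:=(1+2w)e^{1+2w}/(1+a)^2$.

\begin{cor}\label{cor:trees}
For standard lamps over the lazy simple random walk on $T_n$, and every $\eps\in(0,1)$,
\[
 \tl(\eps)=(2\kappa^2+o_p(1))\,n(\log n)^2.
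\]
For the uniform random recursive tree, where $a=0$, the constant is $2e$.
\end{cor}

The factor $2$ is due to laziness, and $o_p(1)$ denotes a term tending to zero in probability.
Behind Theorem~\ref{thm:profile} lies a sharp threshold for every monotone property of the range of a Markov chain.

\begin{thm}\label{thm:threshold}
There are universal constants $C,c>0$ with the following property.
Let $P$ be an irreducible chain on $V$, and let $\cA$ be a nonempty family of subsets of $V$ that is closed under taking supersets.
Let $T:=\min\{t:\{X_0,\dots,X_t\}\in\cA\}$. Then, for all $x\in V$ and $\lambda\ge0$,
\[
 \Pp_x\left(\bigl|\sqrt T-\sqrt{\E_x[T]}\bigr|\ge\lambda\sqrt{\thit}\right)\le Ce^{-c\lambda^2}.
\]
\end{thm}

When $\cA=\{V\}$ and $P$ is reversible, such a bound follows from Zhai's theorem~\cite{Zhai}, which extends Ding's result for trees~\cite{Ding}.
Their proofs use the Gaussian free field, and ours is elementary.

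Let us describe how cutoff can be proved without knowing where it occurs.
Suppose that at time $t$ some test distinguishes the chain from equilibrium with a small advantage $\eps$.
We want a test that almost always succeeds at a slightly earlier time.
A law with bounded density mixes in about $\theta$ steps.
So shortly before time $t$ the chain must lie, with probability at least $\eps/2$, in a set $D$ of very small stationary measure.
The new test takes the observed state, runs the chain forward for a while, and asks whether the chance of landing in $D$ exceeds a small threshold.
In equilibrium this rarely happens.

Two sources of randomness could make the new test fail on the true chain.
The first is the values of the lamps given the path of the walker.
These hardly matter, because each lamp is very likely to be refreshed during the forward run.
The second is the path itself, which might have ruled out $D$ already.
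For standard lamps we exclude this using Theorem~\ref{thm:threshold}.
For general lamps there is no monotonicity, and we use the fact that permuting the excursions of the walker does not change the law of the lamps.

\section{Background}

\subsection{Hitting and mixing times}

Throughout, $C$ and $c$ are positive universal constants that may change from line to line.
Note that $\thit\ge1$.
We use the following standard facts; see \cite[Chapters 4, 6, 10, 12 and 18]{LP}, and \cite[Proposition~2.3]{AF} for (e).

\begin{lem}\label{lem:facts}
Consider a finite irreducible chain, with the notation used above for $P$.
\begin{enumerate}
\item[(a)] The distance $d_P$ is nonincreasing, $d_P(k\tmix)\le2^{-k}$ for integers $k\ge0$, and $\thit\le2\max_v\E_\pi[\tau_v]$.
\item[(b)] If the chain is lazy and reversible, then $\tmix\le2\thit+1$.
\item[(c)] If it is reversible, then $P^{2t}(x,y)\ge(1-4d_P(t))\pi(y)$ for all $x,y$.
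\item[(d)] If it is reversible and aperiodic, then $d_P(t)^{1/t}\to1-1/t_{\mathrm{rel}}$, where $t_{\mathrm{rel}}$ is the relaxation time. For a sequence of such chains with $\tmix\to\infty$, cutoff implies $t_{\mathrm{rel}}=o(\tmix)$.
\item[(e)] If $X_0$ is fixed and $\rho$ is an integrable stopping time with $X_\rho=X_0$, then the expected number of steps from $x$ to $y$ up to time $\rho$ is $\pi(x)P(x,y)\E[\rho]$.
\end{enumerate}
\end{lem}

For the walk started at $x$, a \textbf{loop time} is either the first return time to $x$, or the first time $k\ge b$ with $X_k=x$, where $b\ge\thit$ is an integer.
The mean of a loop time is $1/\pi(x)$ in the first case, and lies in $[b,2b]$ in the second.

\begin{lem}\label{lem:renewal}
Let $\rho_1,\rho_2,\dots$ be independent copies of a loop time $\rho$. For $j>0$ and $J=\lfloor j/(2\E[\rho])\rfloor$,
\[
 \Pp(\rho_1+\dots+\rho_J>j)\le8\thit/j.
\]
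\end{lem}

\begin{proof}
Apply the Markov property in the identity $Y(Y+1)/2=\sum_{k\ge0}(Y-k)^+$, valid for integers $Y\ge0$.
This gives $\E_y[\tau_x^2]\le2\thit^2$ for every $y$, and $\E[\rho^2]\le2(1+\thit)\E[\rho]$ when $\rho$ is the first return time.
Hence $\var(\rho)\le4\thit\E[\rho]$ for both kinds of loop time.
The sum has mean at most $j/2$ and variance at most $2j\thit$, so Chebyshev's inequality applies.
\end{proof}

\subsection{The lamps given the walk}

Let $\cF_t:=\sigma(X_0,\dots,X_t)$. This filtration contains no information about the lamp transitions.
By time $t$, the lamp at $v$ has made
\[
 N_v(t):=\#\{0\le k<t:X_k=v\}+\#\{0<k\le t:X_k=v\}
\]
transitions. Given $\cF_t$, the lamps $\sigma_t(v)$ are independent, with laws $Q^{N_v(t)}(\sigma_0(v),\cdot)$.

The separation distance $\sep(k):=\max_{h,h'}(1-Q^k(h,h')/\nu(h'))$ is submultiplicative, so $\sep(k)\le2^{-\lfloor k/r\rfloor}$. Define
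\[
 p(s):=\max_{x,v}\E_x[\sep(N_v(s))].
\]
For standard lamps and $s\ge1$ we have $p(s)\le\max_{x,v}\Pp_x(\tau_v>s)$. Markov's inequality, iterated, and Lemma~\ref{lem:facts}(a) then give
\begin{equation}\label{eq:p-standard}
 p(s)+d_P(s)\le Ce^{-cs/\theta}.
\end{equation}
For general lamps, the walk hits $v$ by time $s/2$ except with probability $2\thit/s$.
By Lemma~\ref{lem:renewal}, it then returns $\lfloor s\pi(v)/4\rfloor$ times within $s/2$ more steps, except with probability $16\thit/s$.
Therefore, along any sequence of chains,
\begin{equation}\label{eq:p-general}
 p(s)+d_P(s)\to0\qquad\text{if }s/\Theta\to\infty.
\end{equation}

The next lemma is a variant of the revealment bounds of Schramm and Steif~\cite{SS} and Galicza and Pete~\cite{GP}.

\begin{lem}\label{lem:forget}
Let $f:H^V\times V\to[0,1]$ and $x\in V$. If $\sigma$ has any product law on $H^V$, then
\[
 \var\bigl(\Pl^sf(\sigma,x)\bigr)\le p(s).
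\]
Moreover, $\|\Pl^sf-\Pi f\|_{L^2(\Pi)}^2\le p(s)+d_P(s)^2$.
\end{lem}

\begin{proof}
We can write $Q^k(h,\cdot)=(1-\sep(k))\nu+\sep(k)R_k(h,\cdot)$ with $R_k$ a stochastic matrix.
Run the walk from $x$ for $s$ steps, and then put each $v$ into a set $W$ independently with probability $\sep(N_v(s))$.
Update the lamp at $v\in W$ by $R_{N_v(s)}$, and sample the other lamps from $\nu$.
This shows that $g:=\Pl^sf(\cdot,x)$ is the mean of a random function $u:H^V\to[0,1]$ that depends only on the coordinates in $W$, where $\Pp(v\in W)\le p(s)$ for each $v$.

Let $g=\sum_{A\subseteq V}g_A$ and $u=\sum_{A\subseteq V}u_A$ be the orthogonal Hoeffding decompositions under the given product law.
Since $u_A=0$ unless $A\subseteq W$, we have $g_A=\E[u_A\ind_{\{A\subseteq W\}}]$.
For $A\ne\emptyset$, the Cauchy--Schwarz inequality gives $\|g_A\|_2^2\le p(s)\,\E\|u_A\|_2^2$.
Summing over $A\neq\emptyset$ proves the first claim.

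If $\sigma\sim\nu^{\otimes V}$, then $g(\sigma)$ has mean $\E_x[\bar f(X_s)]$, where $\bar f(y):=\int f(\cdot,y)\,d\nu^{\otimes V}$.
This is within $d_P(s)$ of $\Pi f$. Averaging over $x\sim\pi$ gives the second claim.
\end{proof}

\subsection{Cover times of recursive trees}

We need the following only for Corollary~\ref{cor:trees}.

\begin{thm}[\cite{AGM}, Theorem~1 and the proof of Corollary~2]\label{thm:AGM}
For the non-lazy simple random walk on $T_n$ started at the root, both $\taucov$ and $\tcov$ equal $(\kappa^2+o_p(1))n(\log n)^2$, and $\thit=O_p(n\log n)$.
\end{thm}

We also use the continuous-time construction recalled in \cite{AGM}, in which a vertex with $k$ children gives birth at rate $1+ak$.
A tree with $s$ vertices then grows at total rate $(1+a)s-a$.
The time $\beta_n$ at which it reaches $n$ vertices satisfies $\beta_n/\log n\to1/(1+a)$ almost surely.

\section{Proofs}

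\subsection{Thresholds for the range}

We study the Doob martingale of $T$, as Aldous~\cite{Aldous16} does for increasing set-valued processes.
We need to show that the walk is unlikely to make much progress in a period of length $\thit$.
A single step makes only limited progress, so a large gain requires many moderate gains in succession.
This is the iteration used in Khas'minskii's lemma.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Put $b:=\lceil\thit\rceil$ and $m:=\E_x[T]$. For $S\subseteq V$ and $y\in V$, define
\[
 h(S,y):=\E_y\bigl[\min\{t:S\cup\{X_0,\dots,X_t\}\in\cA\}\bigr].
\]
This is nonincreasing in $S$, and for all $y,z,v$,
\begin{equation}\label{eq:lipschitz}
 h(S,y)\le h(S,z)+b,\qquad h(S,y)\le h(S\cup\{v\},y)+b.
\end{equation}
For the first inequality, wait until the walk hits $z$ and discard the sites visited so far.
For the second, wait until the union of $S\cup\{v\}$ and the range belongs to $\cA$, and then wait for a visit to $v$.

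Let $R_t:=\{X_0,\dots,X_t\}$, and set
\[
 G_t:=h(R_t,x),\qquad M_t:=\E_x[T\mid\cF_t]=t\wedge T+h(R_t,X_t).
\]
By \eqref{eq:lipschitz}, we have $0\le G_t-G_{t+1}\le b$ and $|M_t-t\wedge T-G_t|\le b$.
Since $M$ is a martingale, every finite stopping time $\rho$ satisfies $\E[G_\rho-G_{\rho+b}\mid\cF_\rho]\le3b$. Hence
\[
 \Pp(G_\rho-G_{\rho+b}>6b\mid\cF_\rho)\le1/2.
\]
Starting at time $t$, stop each time that $G$ has fallen by more than $6b$ since the previous stop.
Each such fall is at most $7b$.
So a total fall of more than $7kb$ by time $t+b$ requires $k$ stops, each within $b$ steps of the one before. It follows that
\[
 \Pp(G_t-G_{t+b}>7kb\mid\cF_t)\le2^{-k}\qquad\text{for integers }k\ge0.
\]

The increment $\Delta_i:=M_{(i+1)b}-M_{ib}$ has conditional mean zero and vanishes on $\{T\le ib\}$.
It also satisfies $|\Delta_i|\le3b+G_{ib}-G_{(i+1)b}$.
Thus there are universal constants $C_0,c_0>0$ such that
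\[
 \E[e^{s\Delta_i}\mid\cF_{ib}]\le\exp\bigl(C_0s^2b^2\ind_{\{T>ib\}}\bigr)\qquad\text{for }|s|\le c_0/b.
\]
We may assume that $c_0\le1/(2C_0)$.
At most $T/b+1$ indices $i\ge0$ have $ib<T$.
Applying Fatou's lemma to the associated exponential supermartingale gives
\[
 \E_x\exp\bigl(s(T-m)-C_0s^2b(T+b)\bigr)\le1.
\]
Given $u\ge0$ with $u\ne m$, take $s=c_0(u-m)/(b\max\{u,m\})$.
Consider the event $\{T\ge u\}$ if $u>m$, and the event $\{T\le u\}$ if $u<m$.
On this event the exponent is at least $s(u-m)/2-C_0c_0^2$.
Its probability is therefore at most
\[
 C\exp\left(-\frac{c_0(u-m)^2}{2b\max\{u,m\}}\right)\le C\exp\left(-\frac{c_0(\sqrt u-\sqrt m)^2}{2b}\right).
\]
Since $b\le2\thit$, the theorem follows.
\end{proof}

\subsection{From weak tests to strong tests}

The two lemmas here hold for every lamplighter chain.
The first produces a set of small stationary measure that the chain has a fair chance to occupy.
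Truncating the density in this way is a familiar step, used for example in \cite{Salez}.

\begin{lem}\label{lem:rare}
Start the chain at $\xi$, and let $t\ge s\ge0$ and $K\ge1$.
Let $Z$ be the density of $\Xi_{t-s}$ with respect to $\Pi$, and put $D:=\{Z>K\}$.
Then $\Pi(D)\le1/K$ and
\[
 \Pp(\Xi_{t-s}\in D)\ge d_\xi(t)-\sqrt{K\bigl(p(s)+d_P(s)^2\bigr)}.
\]
\end{lem}

\begin{proof}
The first claim is Markov's inequality. For any indicator function $f$,
\[
 \E[f(\Xi_t)]-\Pi f=\int Z\,(\Pl^sf-\Pi f)\,d\Pi\le\Pp(\Xi_{t-s}\in D)+\|Z\ind_{D^c}\|_2\,\|\Pl^sf-\Pi f\|_2.
\]
Now use $\|Z\ind_{D^c}\|_2^2\le K$ and Lemma~\ref{lem:forget}.
\end{proof}

The second lemma removes the randomness of the lamps and leaves a question about the walk alone.

\begin{lem}\label{lem:amplify}
Start the chain at $\xi$. For $f:H^V\times V\to[0,1]$, times $t,s\ge0$ and $\eta>0$,
\[
 d_\xi(t)\ge\Pp\bigl(\E[f(\Xi_{t+s})\mid\cF_t]\ge\eta\bigr)-\frac{4p(s)}{\eta^2}-\frac{2\,\Pi f}{\eta}.
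\]
\end{lem}

\begin{proof}
Let $D':=\{\Pl^sf\ge\eta/2\}$. By stationarity and Markov's inequality, $\Pi(D')\le2\,\Pi f/\eta$.
Given $\cF_t$, the position $X_t$ is fixed and $\sigma_t$ has a product law.
So $\Pl^sf(\Xi_t)$ has conditional variance at most $p(s)$, by Lemma~\ref{lem:forget}.
Its conditional mean is $\E[f(\Xi_{t+s})\mid\cF_t]$.
When this mean is at least $\eta$, Chebyshev's inequality gives $\Pp(\Xi_t\notin D'\mid\cF_t)\le4p(s)/\eta^2$.
Finally, $d_\xi(t)\ge\Pp(\Xi_t\in D')-\Pi(D')$.
\end{proof}

\subsection{Standard lamps}

Write $U_t:=V\setminus\{X_0,\dots,X_t\}$ for the unvisited set.
For $U\subseteq V$, let $\sigma^U$ be a random configuration that equals $\sigma_0$ on $U$ and is uniform elsewhere.
With standard lamps and $t\ge1$, the conditional law of $\sigma_t$ given the walk is that of $\sigma^{U_t}$.

\begin{prop}\label{prop:boost}
There is a universal constant $C_*$ such that the following holds for standard lamps and $\eps\in(0,1/4]$.
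If $d(t)\ge\eps$ and $\sqrt{t'}\le\sqrt t-C_*\sqrt{\theta\log(1/\eps)}$, then $d(t')\ge1-\eps$.
\end{prop}

\begin{proof}
Start at a state $\xi=(\sigma_0,x)$ with $d_\xi(t)\ge\eps$, and put $L:=\log(1/\eps)$.
By \eqref{eq:p-standard}, we can choose an integer $1\le s\le C\theta L$ with $p(s)+d_P(s)\le\eps^{20}$.
If $C_*$ is large enough, then $t>2s$.
Lemma~\ref{lem:rare} with $K=\eps^{-10}$ gives a set $D=\{Z>K\}$ with
\[
 \Pi(D)\le\eps^{10},\qquad\Pp(\Xi_{t-s}\in D)\ge\eps/2.
\]
The density here is
\[
 Z(\sigma,y)=\frac1{\pi(y)}\,\E_x\Bigl[|H|^{|U_{t-s}|}\,\ind_{\{\sigma=\sigma_0\text{ on }U_{t-s}\}}\,\ind_{\{X_{t-s}=y\}}\Bigr],
\]
which is a nondecreasing function of the set of sites where $\sigma$ agrees with $\sigma_0$.
Consequently
\[
 \varphi(U,y):=\Pp\bigl((\sigma^U,y)\in D\bigr)\qquad\text{and}\qquad\bar\varphi(U):=\sum_y\pi(y)\varphi(U,y)
\]
are nondecreasing in $U$. Using this and then the Markov property at time $t-2s$, we obtain
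\[
 \eps/2\le\E[\varphi(U_{t-s},X_{t-s})]\le\E[\varphi(U_{t-2s},X_{t-s})]\le\E[\bar\varphi(U_{t-2s})]+d_P(s).
\]
So $\E[\bar\varphi(U_{t-2s})]\ge2\eps^3$, and $\bar\varphi(U_{t-2s})\ge\eps^3$ with probability at least $\eps^3$.

Let $\cA:=\{S:\bar\varphi(V\setminus S)<\eps^3\}$.
This family is closed under taking supersets, and it contains $V$ because $\bar\varphi(\emptyset)=\Pi(D)$.
The corresponding time $T$ satisfies $\Pp(T>t-2s)\ge\eps^3$.
By the upper tail in Theorem~\ref{thm:threshold},
\[
 \sqrt{\E[T]}\ge\sqrt{t-2s}-C\sqrt{\thit L}\ge\sqrt t-C\sqrt{\theta L}.
\]
If $C_*$ is large enough, the lower tail now gives $\Pp(T\le t'+s)\le\eps^3$.
Hence, with probability at least $1-2\eps^3$, we have $\Pp(T>t'+s\mid\cF_{t'})\ge1/2$, and therefore
\[
 \E[\bar\varphi(U_{t'+s})\mid\cF_{t'}]\ge\eps^3/2.
\]
Define $f(\sigma,z):=\sum_y\pi(y)\ind_D(\sigma,y)$, which does not depend on $z$.
Then $\Pi f=\Pi(D)$ and $\E[f(\Xi_{t'+s})\mid\cF_{t'+s}]=\bar\varphi(U_{t'+s})$.
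Lemma~\ref{lem:amplify} with $\eta=\eps^3/2$ yields
\[
 d(t')\ge1-2\eps^3-16\eps^{14}-4\eps^7\ge1-\eps.\qedhere
\]
\end{proof}

We also need two lower bounds, which follow the arguments of \cite{PR} and \cite[Chapter~19]{LP}.
Standard lamps satisfy the hypothesis on $Q$.

\begin{lem}\label{lem:lower}
Suppose that $P$ is lazy and reversible, and that $Q$ is reversible with nonnegative eigenvalues. Then, for all $x$ and $t$,
\[
 \Pp_x(\taucov\le2t)\ge1-4d(t)\qquad\text{and}\qquad d(t)\ge\tfrac12e^{-4t/\thit}.
\]
\end{lem}

\begin{proof}
The chain $\Pl$ is reversible, and $Q^k(h,h)\ge\nu(h)$ for all $k$.
Choose $h$ with $\nu(h)\le1/2$, and start with all lamps equal to $h$.
The probability that no lamp equals $h$ at time $2t$ is
\[
 \E_x\prod_v\bigl(1-Q^{N_v(2t)}(h,h)\bigr)\le(1-\nu(h))^{|V|}\,\Pp_x(\taucov\le2t).
\]
By Lemma~\ref{lem:facts}(c) applied to $\Pl$, it is at least $(1-4d(t))(1-\nu(h))^{|V|}$. This proves the first claim.

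For the second, looking at the lamp at $v$ gives
\[
 d(t)\ge\E_x[Q^{N_v(t)}(h,h)]-\nu(h)\ge\tfrac12\Pp_x(\tau_v>t).
\]
Let $\lambda_v$ be the spectral radius of $P$ restricted to $V\setminus\{v\}$.
Then $\max_x\Pp_x(\tau_v>t)\ge\lambda_v^t$, and $\lambda_v\ge1/2$ by laziness.
Reversibility gives $\Pp_\pi(\tau_v>t)\le\lambda_v^t$, so $\E_\pi[\tau_v]\le1/(1-\lambda_v)$.
By Lemma~\ref{lem:facts}(a), some $v$ has $1-\lambda_v\le2/\thit$.
For this $v$, we have $\lambda_v\ge e^{-2(1-\lambda_v)}\ge e^{-4/\thit}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Suppose first that $t\ge\tl$ and $d(t)>0$, and apply Proposition~\ref{prop:boost} with $\eps=d(t)$.
Since $d(\tl)\le1/4<1-\eps$, we must have $\sqrt t-\sqrt{\tl}<C_*\sqrt{\theta\log(1/\eps)}$.
This is \eqref{eq:profile} for $t\ge\tl$.

Next, $d(\tl-1)>1/4$. So for every $\eps\le1/4$ the proposition gives $1-d(t)\le\eps$ whenever
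$\sqrt t\le\sqrt{\tl}-1-C_*\sqrt{\theta\log(1/\eps)}$.
After adjusting the constants, this is \eqref{eq:profile} for $t<\tl$.

Now let $P$ be lazy and reversible. Lemma~\ref{lem:facts}(b) gives $\theta\le4\thit$.
On $\{\taucov\le t\}$, the lamps at time $t+s$ are uniform given the walk. Hence
\[
 d(t+s)\le\max_x\Pp_x(\taucov>t)+d_P(s).
\]
Take $s=3\tmix$ and $t=\lceil(\sqrt{\tcov}+C\sqrt{\thit})^2\rceil$.
By Theorem~\ref{thm:threshold} with $\cA=\{V\}$, both terms are at most $1/8$ for a suitable $C$.
This proves the upper bound in \eqref{eq:location}.

For the lower bound, Lemma~\ref{lem:lower} gives $\Pp_x(\taucov\le2\tl(1/8))\ge1/2$ for all $x$.
By Theorem~\ref{thm:threshold}, it follows that $\sqrt{\tcov}\le\sqrt{2\tl(1/8)}+C\sqrt{\thit}$.
Finally, $\sqrt{\tl(1/8)}\le\sqrt{\tl}+C\sqrt{\thit}$ by \eqref{eq:profile}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\thit=o(\tcov)$, then $\theta=o(\tl)$ by \eqref{eq:location}, and \eqref{eq:profile} gives cutoff.
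Otherwise there is a subsequence along which $\tcov=O(\thit)$.
By \eqref{eq:location}, there is then a constant $B$ with $\tl\le B\thit$ along this subsequence.
Lemma~\ref{lem:lower} gives $\tl(\eps)\ge\frac14\thit\log(1/(2\eps))$.
For small enough $\eps$ this is at least $2\tl\ge2\tl(1-\eps)$, so there is no cutoff.
\end{proof}

\subsection{General lamps}

The \textbf{transition counts} of a path record how many steps it makes from $x$ to $y$, for each pair $(x,y)$.
Given the starting point, they determine the endpoint and all the numbers $N_v$.
We show that an event of positive probability that depends only on these counts is unlikely to be nearly ruled out before the last stretch of the path.

\begin{prop}\label{prop:stable}
For all $\eps,\delta\in(0,1)$ there are $\eta>0$ and $K<\infty$ such that the following holds for every base chain and starting point.
Let $t\ge K\Theta$, and let $F\in[0,1]$ be a function of the transition counts of $(X_0,\dots,X_t)$ with $\E[F]\ge\eps$. Then
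\[
 \Pp\bigl(\E[F\mid\cF_k]\ge\eta\text{ for all }k\le(1-\delta)t\bigr)\ge1-\eps.
\]
\end{prop}

This plays the role of a reverse hypercontractive inequality; compare \cite{MOS} for product spaces.
The proof uses the exchangeability of loops, which underlies the work of Diaconis and Freedman~\cite{DF}.

\begin{lem}\label{lem:exchange}
Start the walk at $x$, and let $F\in[0,1]$ be a function of the transition counts of its first $j$ steps, with $m:=\E[F]>0$.
Let $\rho$ be a loop time, $J:=\lfloor j/(2\E[\rho])\rfloor$ and $A\in\cF_\rho$. If
\[
 j\ge64\thit/m\qquad\text{and}\qquad J\,\Pp(A)\ge32\log(8/m),
\]
then $\E[F\mid A]>m/2$.
\end{lem}

\begin{proof}
Apply the stopping rule $\rho$ repeatedly.
This splits the walk into $J$ independent, identically distributed loops at $x$, followed by an independent walk from $x$.
Let $G$ be the event that the loops have total length at most $j$.
By Lemma~\ref{lem:renewal}, $\Pp(G^c)\le m/8$.

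Put $\alpha:=\Pp(A)$, and let $S$ be the number of the $J$ loops that have the property $A$.
Then $S$ is binomial, and Chernoff's bound gives $\Pp(S<3J\alpha/4)\le e^{-J\alpha/32}\le m/8$.
The variable $F\ind_G$ is unchanged when the loops are permuted. Therefore
\[
 \E[F\ind_A]\ge\E[F\ind_G\ind_A]=\E\Bigl[F\ind_G\frac SJ\Bigr]\ge\frac{3\alpha}4\Bigl(m-\frac m8-\frac m8\Bigr)>\frac{\alpha m}2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
For $i\ge1$, put
\[
 \ell_i:=4^{-i}\eps,\qquad a_i:=\frac{\delta}{300\log(16/\ell_i)},\qquad b_i:=\lfloor a_it\rfloor.
\]
Since $\sum_ia_i=\infty$, we can choose $I=I(\eps,\delta)$ such that independent fair bits $\zeta_i'\in\{0,1\}$ satisfy
\begin{equation}\label{eq:bits}
 \Pp\Bigl(\sum_{1\le i<I}a_i\zeta'_i\le1\Bigr)\le\eps.
\end{equation}
Set $\eta:=\ell_I$. We take $K$ large in terms of $\eps$, $\delta$ and $I$, and in particular so that $b_i\ge\thit$ for $i\le I$.

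Let $M_k:=\E[F\mid\cF_k]$.
Condition on $\cF_k$, where $k\le(1-\delta)t$, and suppose that $X_k=x$ and $m:=M_k\ge\eta/2$.
Then $F$ is a function of the transition counts of the remaining $j=t-k\ge\delta K\Theta$ steps.
The first hypothesis of Lemma~\ref{lem:exchange} holds if $K$ is large.
We apply that lemma in two ways.

First, let $\rho$ be the first return time, and let $A$ be the event that the next step is to $y$, where $P(x,y)>0$.
Then $J\,\Pp(A)\ge j\pi(x)P(x,y)/4\ge\delta K/4$, which exceeds $32\log(8/m)$ for large $K$. Hence
\begin{equation}\label{eq:harnack}
 M_{k+1}>M_k/2\qquad\text{almost surely.}
\end{equation}

Second, suppose that $m>\ell_i/2$ for some $i\le I$.
Let $A$ be the event that $M$ falls to $m/2$ or below within the next $b_i$ steps, and let $\rho$ be the loop time with parameter $b_i$.
Then
\[
 J\ge\frac j{4b_i}-1\ge75\log(8/m)-1\ge64\log(8/m).
\]
If $A$ had probability at least $1/2$, the lemma would give $\E[F\mid A]>m/2$, contrary to optional stopping. So
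\begin{equation}\label{eq:halving}
 \Pp(A\mid\cF_k)<1/2.
\end{equation}

Now let $S_i:=\inf\{k:M_k\le\ell_i\}$. Since $M_0\ge\eps$, we have $S_i\ge1$.
For $i\le I$, on the event $\{S_i\le(1-\delta)t\}$, \eqref{eq:harnack} gives $M_{S_i}>\ell_i/2$.
To reach $\ell_{i+1}=\ell_i/4$, the martingale must then lose at least half its value.

Let $\zeta_i$ be the indicator of the event that $S_i>(1-\delta)t$ or $S_{i+1}>S_i+b_i$.
By \eqref{eq:halving}, $\Pp(\zeta_i=1\mid\cF_{S_i})\ge1/2$, and $\zeta_1,\dots,\zeta_{i-1}$ are $\cF_{S_i}$-measurable.
Thus $(\zeta_i)_{i<I}$ stochastically dominates a sequence of independent fair bits.
On $\{S_I\le(1-\delta)t\}$ we have
\[
 \sum_{1\le i<I}a_it\,\zeta_i\le\sum_{1\le i<I}(S_{i+1}-S_i)\le t.
\]
By \eqref{eq:bits}, this event has probability at most $\eps$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $\eps,\delta\in(0,1/4)$, and put $t:=\tl(\eps)-1$ and $s:=\lceil\delta t\rceil$.
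Then $s/\Theta\to\infty$, so $p(s)+d_P(s)\to0$ by \eqref{eq:p-general}.
Start at a state $\xi$ with $d_\xi(t)>\eps$.
Lemma~\ref{lem:rare}, with $K\to\infty$ slowly enough, gives sets $D$ with $\Pi(D)\to0$ and, eventually, $\Pp(\Xi_{t-s}\in D)\ge\eps/2$.

The variable $F:=\Pp(\Xi_{t-s}\in D\mid\cF_{t-s})$ is a function of the transition counts of the first $t-s$ steps.
Also $t-2s\le(1-\delta)(t-s)$.
By Proposition~\ref{prop:stable}, there is $\eta=\eta(\eps,\delta)>0$ such that, eventually,
\[
 \Pp\bigl(\E[\ind_D(\Xi_{t-s})\mid\cF_{t-2s}]\ge\eta\bigr)\ge1-\eps/2.
\]
Lemma~\ref{lem:amplify} now gives $d(t-2s)\ge1-\eps/2-o(1)$.
Hence $\tl(1-\eps)\ge(1-2\delta-o(1))\,\tl(\eps)$.
As $\eps$ and $\delta$ can be taken arbitrarily small, there is cutoff.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
The mean return time $1/\pi(x)$ is at most $1+\thit$, so $\thit\ge n-1$.
Since $r$ is fixed and there are $O(n)$ edges, it follows that $\Theta=O(\thit)$.
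The first bound in Lemma~\ref{lem:lower} gives $\tcov\le4\tl(1/8)\le12\tl$.
In particular $\tl\to\infty$, so cutoff implies the product condition, by Lemma~\ref{lem:facts}(d).

By the second bound in Lemma~\ref{lem:lower} and Lemma~\ref{lem:facts}(d), the relaxation time of $\Pl$ is at least $\thit/4$.
Thus either the product condition or the condition $\thit=o(\tcov)$ implies that $\Theta=o(\tl)$, and Theorem~\ref{thm:general} applies.
\end{proof}

\subsection{Recursive trees}

The idea is that, shortly before the cover time, a whole subtree is still unvisited, and it is large enough to be noticed.

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Laziness doubles expected hitting and cover times.
So Theorems~\ref{thm:profile} and~\ref{thm:AGM} give $\tl(\eps)\le(2\kappa^2+o_p(1))n(\log n)^2$.

For the lower bound, fix $\delta\in(0,1/3)$ and put $k:=\lceil n^{1-\delta}\rceil$.
Let $A$ be the set of vertices of $T_k$ whose subtree of descendants in $T_n$ has at least $2\log_2n$ vertices.
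Run a simple random walk on $T_k$ from the root, independently of the later growth of the tree, and let $v_*$ be the last vertex that it discovers.

In the continuous-time construction, the subtree of $v_*$ grows after time $\beta_k$ at rate $(1+a)s-a$ when it has $s$ vertices.
It therefore reaches size $2\log_2n$ within time $O_p(\log\log n)$.
Since $\beta_n-\beta_k=(\delta/(1+a)+o_p(1))\log n$, we have $v_*\in A$ with probability tending to one.
On this event the walk needs its full cover time to visit all of $A$.
Let $\rho'$ be the time of its first visit to the root after covering $A$. By Theorem~\ref{thm:AGM},
\[
 \E[\rho'\mid T_n]\ge(\kappa^2-o_p(1))\,k(\log k)^2.
\]

Define $\rho$ in the same way for the lazy walk on $T_n$.
The steps of that walk along edges of $T_k$ form a simple random walk on $T_k$.
Counting the traversals of a fixed edge of $T_k$ with Lemma~\ref{lem:facts}(e), we find that
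\[
 \E[\rho\mid T_n]=\frac{2(n-1)}{k-1}\,\E[\rho'\mid T_n]\ge\bigl(2(1-\delta)^2\kappa^2-o_p(1)\bigr)n(\log n)^2.
\]
The expected time to cover $A$ is smaller by at most $\thit=O_p(n\log n)$.

Apply Theorem~\ref{thm:threshold} to the family of supersets of $A$.
At time $t=\lfloor2(1-3\delta)\kappa^2n(\log n)^2\rfloor$, with conditional probability $1-o_p(1)$, some vertex of $A$ is unvisited.
Its whole subtree is then unvisited, and all the lamps there have their initial values.
Under $\Pi$, the probability that the subtree of some vertex of $A$ has all its initial values is at most $n\cdot n^{-2}$.
Thus $d(t)=1-o_p(1)$, and letting $\delta\to0$ completes the proof.
\end{proof}

\appendix
\section{The window in the case of two cliques}\label{app:window}

Take standard lamps with $H=\{0,1\}$ over $V=\{1,2\}\times\{1,\dots,n\}$.
At each step the walker holds with probability $1/2$.
Otherwise it makes a \textbf{move}, in which it resamples its second coordinate uniformly and switches its first coordinate with probability $1/n$.
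This chain is lazy and reversible, with $\thit$ of order $n$ and $\tcov$ of order $n\log n$.
We show that, for fixed $\lambda>0$ and $t=\lfloor2n\log n+\lambda n\sqrt{\log n}\rfloor$,
\[
 d(t)\to\Pp(|Y|>\lambda/2),
\]
where $Y$ is standard normal.
The window therefore has order $n\sqrt{\log n}$, which is the order of $\sqrt{\thit\tcov}$.

By symmetry, we may start with all lamps equal to $0$.
Let $m_1$ and $m_2$ be the numbers of moves that end in the two halves of $V$ by time $t$.
Their sum is $t/2+O_p(\sqrt t)$.
The numbers of moves between switches are independent geometric variables of mean $n$.
By the central limit theorem, $Y_n:=(m_1-m_2)/(n\sqrt{\log n})$ converges in law to $Y$, and
\[
 \min\{m_1,m_2\}=\tfrac12n\log n+\bigl(\tfrac\lambda4-\tfrac12|Y_n|+o_p(1)\bigr)n\sqrt{\log n}.
\]
Given $m_i$, the number of unvisited sites in half $i$ has mean $(n+O(1))(1-1/n)^{m_i}$, and its variance is at most its mean.

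Fix $\delta>0$. If $|Y_n|>\lambda/2+\delta$, then with high probability one half has at least $\sqrt n(\log n)^2$ unvisited sites.
That half then has more than $n/2+\sqrt n\log n$ lamps equal to $0$, an event of $\Pi$-probability $o(1)$.
This gives the lower bound on $d(t)$.

If $|Y_n|<\lambda/2-\delta$, then with high probability both halves have $o(\sqrt n)$ unvisited sites.
Condition on these two numbers and on $X_t$.
In each half, the unvisited set is uniform among the sets of its size that avoid $X_0$ and $X_t$.
For two conditionally independent copies $U,U'$ of the unvisited set, the hypergeometric law gives $\E[2^{|U\cap U'|}]=1+o(1)$.
As in \cite{MP}, this is the squared $L^2$ norm of the density of the lamps, so they are within $o(1)$ of uniform in total variation.
Since $d_P(t)\to0$, the matching upper bound follows on letting $\delta\to0$.

\end{document}
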